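# Almost all real cubics of large even dimension are chiral

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finashin and Kharlamov determined which real non-singular cubic fourfolds are chiral, that is, cannot be deformed into their mirror images. We show that in large even dimension $n$ almost every real cubic is chiral, and we find by how much. The least number of nodal degenerations needed to reach the mirror image is $2^{n/2+o(n)}$ for a random cubic, and its maximum over all cubics is $2^{n+o(n)}$. The same holds in each degree $d\ge3$, with $d-1$ in place of $2$. We also prove that almost all hypersurfaces of fixed even dimension $n\ge2$ and large degree are chiral, and that chirality occurs for all but finitely many pairs $(n,d)$ with $n\ge2$ even and $d\ge3$.

## §1. Introduction

Real hypersurfaces of degree $d$ in $P^{n+1}$ form a real projective space, in which the singular ones form the discriminant. The components of its complement are the *deformation classes*. A non-singular hypersurface $X$ is *chiral* if its image $X'$ under a reflection lies in another class. This can happen only if $n\ge2$ is even and $d\ge3$.

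Cubic surfaces are never chiral, by Klein [Kl], and the chiral quartic surfaces were found by Kharlamov [Kh]. For cubic fourfolds, Finashin and Kharlamov [FK1] gave an arithmetical criterion of chirality and applied it to $M$- and $(M-1)$-cubics. They completed the classification in [FK2]: of the 75 coarse classes, 18 are chiral. The results on quartics and fourfolds depend on the surjectivity of a period map, which is not available for cubics of higher dimension.

Here we treat all large even dimensions, in a quantitative form. Consider the paths from $X$ to $X'$ in which each singular member has a single singular point, an ordinary node. The *mirror distance* $\operatorname{md}(X)$ is the least number of singular members in such a path. It is the distance from $X$ to $X'$ in the adjacency graph of deformation classes, so $X$ is chiral exactly when $\operatorname{md}(X)>0$.

Fix $d\ge3$ and let $n\to\infty$ through even values. Our main result, Theorem 5.1.1, says that
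$$\operatorname{md}(X)=(d-1)^{n/2+o(n)}$$
with probability tending to $1$ for the Kostlan measure [Ko]. Theorem 6.1.1 gives the extremal value,
$$\max_X\operatorname{md}(X)=(d-1)^{n+o(n)}.$$
Theorem 7.1.1 concerns fixed even $n\ge2$: chiral hypersurfaces exist in every degree $d\ge12$, and their probability tends to $1$ as $d\to\infty$. Consequently, chirality is absent for only finitely many of the admissible pairs $(n,d)$. We do not determine these pairs; see §8.

The mechanism in large dimension is the following. A typical form has exponentially many points at which it is nearly singular, and each of them gives a nearby wall of the discriminant. We show that many of these walls obstruct every direction transversal to the orbit of the linear group. Our second moment argument is related to the study of critical points in spherical spin glasses [S]. The truncation of a likelihood ratio in §4 is an idea from [B+], and the estimate of tensor networks by minimal cuts follows [H]. The use of Chebyshev polynomials in §6 goes back to Chmutov. In §7 we use the linking invariant of [VV], local models as in [GW], and a ratio argument in the spirit of [Ke].

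Section 2 excludes approximate symmetries, and Section 3 derives a lower bound for the mirror distance in terms of walls. Section 4 contains the Gaussian estimates. Typical hypersurfaces are treated in Section 5, extremal ones in Section 6, and large degrees in Section 7. Section 8 records what remains open.

## §2. Forms without approximate symmetries

**2.1. Notation.** Put $N=n+2$. Until the end of §6, $d\ge3$ is fixed and $N$ is even and large. The letters $c,C$ denote positive constants independent of $N$, and $\Omega$ stands for $e^{C\sqrt N}$. They may change from line to line. A probability is *overwhelming* if it is $1-O(N^{-A})$ for every $A$.

We identify the space $\mathcal P$ of real forms of degree $d$ on $\mathbb R^N$ with the Euclidean space of symmetric tensors, so that $f(x)=\langle f,x^{\otimes d}\rangle$. A *Kostlan form* $\xi$ is a standard Gaussian vector in $\mathcal P$. Matrices carry the operator norm, and $(A\cdot f)(x)=\langle\nabla f(x),Ax\rangle$.

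Let $\mathcal U\subset\mathcal P$ consist of the forms whose complex hypersurface is non-singular or has a single node. We use the following classical facts [GKZ]. The complement of $\mathcal U$ lies in an algebraic subset of codimension two. The discriminant has degree $N(d-1)^{N-1}$, its differential does not vanish on $\mathcal U$, and
$$\operatorname{Disc}(f\circ g)=(\det g)^w\operatorname{Disc}(f),\qquad w=d(d-1)^{N-1}.\tag{1}$$

**2.2. Rigid forms.** Put $\beta=e^{-2\sqrt N}$, $k=\lceil N/(30d)\rceil$ and $l=\lceil0.9N\rceil$. Let $\eta=e^{-C_0\sqrt N}$, where $C_0$ is sufficiently large in terms of $d$. We call $f$ *rigid* if $\|f\|\le N^d$ and the following hold.

- **(R1)** $\|f|_E\|\ge2\beta$ for every subspace $E$ of dimension $k$.
- **(R2)** $\|\partial_vf|_E\|\ge2\beta$ for every subspace $E$ of dimension $l$ and every unit $v\in E$.
- **(R3)** $\|f\circ g\pm f\|\ge\eta^2$ whenever $\|g\|,\|g^{-1}\|\le e^{6\sqrt N}$ and $\|g-1\|,\|g+1\|\ge1/3$.

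**2.2.1. Lemma.** *If $\|f_0\|\le N^d/2$ and $e^{-\sqrt N}\le\delta\le1$, then $f=f_0+\delta\xi$ is rigid with overwhelming probability.*

*Proof.* The bound on $\|f\|$ is clear. We use the following small ball estimate. If a linear map on $\mathcal P$ is bounded below by $\lambda$ on a subspace of dimension $q$, then the image of $f$ has norm at most $\tau$ with probability at most $(\tau/\lambda\delta)^q$.

For (R1) and (R2), take nets of mesh $\beta N^{-C}$. In (R1) there are at most $N^2$ parameters, while $q\ge cN^3$. In (R2), describing $E$ by a basis of $E^\perp$, there are at most $0.1N^2+N$ parameters, while $q\ge0.4N^2$. Since $\beta/\delta\le\beta^{1/2}$, the union bound suffices in both cases.

We turn to (R3). If $g$ is within a suitable distance $1/\Omega$ of a scalar $s$, then $|s^d\pm1|\ge1/4$, and so $\|f\circ g\pm f\|\ge\|f\|/8\ge\eta^2$. We may thus assume that $g$ is at distance at least $1/\Omega$ from the scalars.

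A *$j$-frame of level $\lambda$* is an orthonormal system $u_1,v_1,\dots,u_j,v_j$ with $|\langle u_i,gv_i\rangle|\ge\lambda$ and $\langle u_i,gv_{i'}\rangle=0$ for $i\ne i'$. An operator with no $1$-frame of level $\lambda$ is within $2\lambda$ of a scalar, as one sees from its symmetric and skew parts. Hence $g$ has a $1$-frame of level $1/\Omega$.

Given a frame with $j\le10$, consider the forms $\psi=\sum\langle u_i,x\rangle\psi_i$, where the $\psi_i$ depend only on the component of $x$ orthogonal to all $u_i,v_i,gv_i$. They form a space of dimension at least $jN^2/3$, and
$$\partial_{v_i}(\psi\circ g\pm\psi)=\langle u_i,gv_i\rangle\,\psi_i\circ g.$$
Therefore
$$\mathbb P\big(\|f\circ g\pm f\|\le\tau\big)\le(\Omega\tau/\lambda)^{jN^2/3}.\tag{2}$$

The matrices having a $10$-frame of level $\eta$ admit an $\eta^2$-net of size $(\Omega/\eta^2)^{N^2}$. By (2), some such matrix violates (R3) with probability at most $(\Omega\eta^{4/3})^{N^2}$.

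For any other $g$, take a maximal frame of level $\eta$. The compression of $g$ to the orthogonal complement of all $u_i,v_i,gv_i,g^Tu_i$ is within $2\eta$ of a scalar. So $g$ is within $2\eta$ of a scalar plus a matrix of rank at most $72$. Such $g$ admit a $6\eta$-net of size $(\Omega/\eta)^{145N}$. By (2), applied with $j=1$ and $\lambda=1/\Omega$, each point of this net contributes at most $(\Omega\eta)^{N^2/3}$. Both totals are negligible when $C_0$ is large. ∎

**2.3. The linear group near a rigid form.**

**2.3.1. Lemma.** *Let $f$ be rigid, and let $B$ be the closed ball about $f$ of radius $r\le e^{-cN}$.*

*(a) If $f_i\in B$ and $f_i\circ g_i$ converges to a point of $\mathcal U$, with $g_i\in GL(N,\mathbb R)$, then a subsequence of the $g_i$ converges in $GL(N,\mathbb R)$.*

*(b) If $f_1,f_2\in B$ and $f_1\circ g=\pm f_2$ with $g\in GL(N,\mathbb R)$, then $\det g>0$.*

*(c) $\|A\cdot f\|\ge\|A\|/\Omega$ for every matrix $A$.*

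*Proof.* Let $e^{a_1}\ge\dots\ge e^{a_N}$ be the singular values of $g$, and let $f_1\in B$. Applying (R1) and (R2) to the spans of the first singular vectors, we get
$$da_k\le\Lambda,\qquad a_1+(d-1)a_l\le\Lambda,\qquad\text{where }\Lambda=\log\big(d\|f_1\circ g\|/\beta\big).\tag{3}$$

(a) Rescale the $g_i$ by a common factor so that $\Lambda\le0$. Then $a_j\le0$ for $j\ge k$, and $a_1\le(d-1)|a_l|$. Hence
$$a_1+\dots+a_{N-1}\le\big(k(d-1)-(N-l)\big)|a_l|\le-|a_l|.$$
The differential of the discriminant is non-zero at the limit. Differentiating (1), we conclude that $w(a_1+\dots+a_{N-1})+(w-d)a_N$ is bounded below along the sequence. Both terms are non-positive, so $a_l$ and $a_N$ are bounded. Then so is $a_1$.

(b) Here $\Lambda\le3\sqrt N$ for both $g$ and $g^{-1}$. By (3) for $g^{-1}$, we have $a_l\ge a_{N+1-k}\ge-3\sqrt N/d$. Thus $a_1\le6\sqrt N$, and symmetrically $a_N\ge-6\sqrt N$. Now $\|f\circ g\mp f\|\le\Omega r<\eta^2$. By (R3), $g$ is within $1/3$ of $1$ or of $-1$. Since $N$ is even, $\det g>0$.

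(c) For $\|A\|=1$, apply (R3) to $g=e^{A/2}$ and use $\|f\circ g-f\|\le C\|A\cdot f\|$. ∎

## §3. Walls and chirality

**3.1. Near-nodes.** Fix a small $\alpha>0$, and put $\varepsilon=e^{-\alpha N}$ and $r=\varepsilon^7$. For a unit vector $p$, let $H_p$ be the Hessian of $f$ at $p$ restricted to $p^\perp$. We call $p$ a *near-node* of $f$ if
$$|\nabla f(p)|\le\varepsilon^9,\qquad|f(p)|\ge\varepsilon^{11},\qquad\|H_p^{-1}\|\le\varepsilon^{-1}.$$
A near-node *blocks* a unit vector $h\in\mathcal P$ if $\operatorname{sgn}f(p)\cdot h(p)\le-\varepsilon$. Distances between points are measured in projective space.

**3.1.1. Lemma.** *Let $\|f\|\le N^d$, and let $h_t$ be a path from $0$ to $rh$ in the ball of radius $r$. If $p$ blocks $h$, then some $f+h_t$ has a singular point within distance $C\varepsilon^6$ of $p$.*

*Proof.* Consider $F_t(y)=(f+h_t)(p+y)$ on the ball $|y|\le4d\varepsilon^6$ in $p^\perp$. We have $|\nabla F_t(0)|\le2dr$, and the Hessian of $F_t$ is $H_p+O(N^d\varepsilon^6)$. So $y\mapsto y-H_p^{-1}\nabla F_t(y)$ is a contraction of this ball. Its fixed point is a critical point of $F_t$, depends continuously on $t$, and has critical value
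$$f(p)+h_t(p)+O(N^d\varepsilon^{12}).$$
At the start this value has the sign of $f(p)$. At the end it has the opposite sign, because $|f(p)|\le\varepsilon^9$ and $r\varepsilon=\varepsilon^8$. So it vanishes for some $t$. ∎

**3.2. Basic criterion.**

**3.2.1. Proposition.** *Let $f$ be a rigid form defining a non-singular hypersurface $X$, and let $L\subset\mathcal P$ be a subspace of codimension at most $N^2$. Suppose that each unit $h\in L$ is blocked by at least $M\ge1$ near-nodes at pairwise distances at least $\varepsilon$. Then $\operatorname{md}(X)\ge M$.*

*Proof.* Let $h\in L$ be a unit vector. Evaluation at a blocking near-node gives $\|h+A\cdot f\|\ge\varepsilon-\varepsilon^9\|A\|$. Lemma 2.3.1(c) gives $\|h+A\cdot f\|\ge\|A\|/\Omega-1$. Together they yield
$$\|h+A\cdot f\|\ge(\varepsilon/\Omega)(\|h\|+\|A\|)\quad\text{for all }h\in L\text{ and all }A.$$
Thus $(h,A)\mapsto h+A\cdot f_1$ is injective for $\|f_1-f\|\le2r$. By the assumption on $L$, it is bijective. Hence
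$$(h,g)\mapsto(f+h)\circ g,\qquad h\in L,\quad\|h\|<2r,\quad\det g>0,$$
is a local diffeomorphism.

Take a path in $\mathcal U$ from $f$ to $\pm f\circ\sigma$, where $\sigma$ is a reflection. Lift it to $(h_t,g_t)$, starting from $(0,1)$. By Lemma 2.3.1(a), the lift continues as long as $\|h_t\|<r$. By Lemma 2.3.1(b), it cannot reach the end of the path in this range.

So there is a first moment at which $\|h_t\|=r$. Lemma 3.1.1, applied to the near-nodes blocking this direction, produces at least $M$ distinct singular points. They occur at distinct moments, since a member of $\mathcal U$ has at most one singular point. ∎

## §4. Auxiliary Gaussian estimates

**4.1. A weight on the sphere.** In §§4–5, $f$ is a Kostlan form and $dp$ is the uniform probability measure on $S^{N-1}$. Let $L_f$ be the orthogonal complement of all the forms $A\cdot f$. Thus $h\in L_f$ if and only if the contraction of $h$ with $f$ along $d-1$ indices vanishes.

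Let $\Pi_p$ be the orthogonal projection onto the space $U_p$ of forms $\langle p,x\rangle^{d-1}\langle v,x\rangle$. The orthonormal coordinates of $\Pi_pf$ are $f(p)$ and $\sqrt d\,f(p,\dots,p,v)$, where $v$ runs through an orthonormal basis of $p^\perp$. Hence
$$u(p):=\|\Pi_pf\|^2=dB_1(p)-(d-1)B_2(p),\qquad B_1=|f(p,\dots,p,\cdot)|^2,\quad B_2=f(p)^2.$$

Put $t=1-\varepsilon^{20}$ and
$$G(p)=(1-t)^{-N/2}\exp\Big(-\frac{t\,u(p)}{2(1-t)}\Big).$$
This is the density, relative to the Kostlan law, of the law in which $\Pi_pf$ is multiplied by $\varepsilon^{10}$. Its Hermite expansion is
$$G=\sum_{k\ge0}G_k,\qquad G_k=\frac{(-t/2)^k}{k!}:\!u^k\!:,$$
where colons denote Wick products in $f$ (see [J, Ch. 3]).

**4.1.1. Proposition.** *Fix $K\ge2$. With overwhelming probability,*
$$\sum_{k\le K}\int h(p)^2G_k(p)\,dp\ge2N^{-d}\|h\|^2\quad\text{for all }h\in L_f.$$

**4.2. Diagrams.** A *diagram* $\Gamma$ is a $d$-valent multigraph with two terminal vertices and $m$ inner vertices. Some of its edges are *marked*, and these form a partial matching of the inner vertices. Let $\nu$ be the number of unmatched inner vertices.

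Place $h$ at the terminals and $f$ at the inner vertices, contract along the edges, and take the Wick product in $f$, treating $h$ as a constant. Multiply by $N^{-((d-1)m+\nu)/2}$ and denote the result by $[\Gamma]$.

The tensor $\int p^{\otimes2s}dp$ is the sum of all pairings divided by $N(N+2)\cdots(N+2s-2)$. Therefore
$$N^d\int h^2:\!B_1^{k-i}B_2^i\!:dp=(1+O(1/N))\sum[\Gamma],\tag{4}$$
where the sum runs over the pairings of the factors $p$. Each $B_1$ supplies two inner vertices joined by a marked edge, and each $B_2$ supplies two unmatched ones.

Loops at a terminal amount to replacing $h$ by an iterated trace. Write $h_a$ for the trace with $a$ indices, so that $h_d=h$, and put $|h|_*^2=\sum_a\|h_a\|^2$.

**4.2.1. Lemma.** *Fix a multigraph with $e$ edges, $d$-valent inner vertices, and two loopless terminals of valences $a,b$. Let $\kappa$ be the least number of edges in a cut separating the terminals. With overwhelming probability, the Wick-ordered contraction is a bilinear form on $(\mathbb R^N)^{\otimes a}\times(\mathbb R^N)^{\otimes b}$ of norm at most $N^{(e-\kappa)/2+0.01}$.*

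*Proof.* The tensor $f$ is the symmetrization of an array $\zeta$ of independent standard Gaussians, so it suffices to treat $\zeta$. Write $\zeta=m^{-1/2}\sum\zeta_i$ with independent copies $\zeta_i$. For a multilinear $T$,
$$:\!T(\zeta,\dots,\zeta)\!:\;=m^{m/2}\,\mathbb E[T(\zeta_1,\dots,\zeta_m)\mid\zeta].$$
By Jensen's inequality, it is enough to bound the moments with independent arrays at the vertices.

In that case Wick's formula gives
$$\mathbb E\operatorname{tr}(TT^*)^q=\sum_{(\pi_v)}\ \prod_{\text{edges }vw}N^{q-\operatorname{dist}(\pi_v,\pi_w)}.$$
Here the $\pi_v$ are pairings of $2q$ symbols, and $\operatorname{dist}(\pi,\pi')$ is $q$ minus the number of cycles of $\pi\cup\pi'$. This is the usual metric on pairings. The terminals carry fixed pairings at distance $q-1$.

By Menger's theorem, the terminals are joined by $\kappa$ edge-disjoint paths. The triangle inequality along these paths bounds the moment by $C_qN^{q(e-\kappa)+\kappa}$. Apply Markov's inequality with $q$ large. ∎

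We assume this estimate for the finitely many graphs used below.

**4.3. Negligible diagrams.** An inner vertex is *absorbed* if at least $d-1$ edges join it to one terminal. A side of a cut is *bare* if it contains no inner vertex. It is *special* if $d\in\{3,4\}$, the cut has $4-d$ edges, and the side consists of a loopless terminal and two inner vertices joined by a marked edge.

**4.3.1. Lemma.** *Let $h\in L_f$. Every diagram is $O(N^{0.01})|h|_*^2$. It is $O(N^{-0.2})|h|_*^2$ unless it has no absorbed vertex and each side of a minimal cut is bare or special.*

*Proof.* Suppose first that no vertex is absorbed. Delete the loops at the terminals and choose a minimal cut. Since $2e=dm+a+b$, Lemma 4.2.1 gives
$$|[\Gamma]|\le N^{(\gamma+\gamma')/4+0.01}|h|_*^2,\qquad\gamma=a-\kappa-(d-2)m_1-2\nu_1.$$
Here $m_1,\nu_1$ count the inner and the unmatched vertices on the side of the first terminal. The number $\gamma'$ is defined in the same way for the other side. We claim that $\gamma\le0$, with equality only for bare or special sides.

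- If $m_1=0$, then $\kappa=a$ and $\gamma=0$.
- If $m_1=1$, let the vertex have $x\le d-2$ edges to the terminal and $y$ loops. Then $\gamma=2(x+y-d+1-\nu_1)$. This is negative, because $x+2y\le d-1+\nu_1$.
- If $m_1\ge2$ and $d\ge5$, then $\gamma<0$.
- If $m_1\ge2$ and $d=4$, then $\gamma\ge0$ forces $(a,\kappa,m_1,\nu_1)=(4,0,2,0)$.
- If $m_1\ge2$ and $d=3$, then $\kappa\equiv a+m_1\pmod 2$, and $\gamma\ge0$ forces $(3,1,2,0)$ or $(3,0,3,0)$. The latter is impossible, since three vertices have no perfect matching.

In the two surviving cases with $m_1=2$, we have $\gamma=0$. The two vertices are matched to each other because $\kappa<2$. This proves the claim.

Now let $v$ be absorbed, and argue by induction on $m$. If $R$ is the product of the other inner factors, then
$$:\!f_vR\!:\;=f_v:\!R\!:-\sum_w:\!R_{vw}\!:.$$
In $R_{vw}$ the vertices $v,w$ are deleted and their half-edges are spliced, with an average over all bijections. The first term contributes zero, since $h\in L_f$.

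Each other term is a diagram with $m-2$ inner vertices, in which we keep the marked edges not incident to $v,w$. It carries the factor $N^{-(d-1)+(\nu'-\nu)/2+s}$, where $\nu'$ counts its unmatched vertices and $s$ counts the circles created by splicing. Always $\nu'-\nu\le2$.

A circle must use a half-edge of $v$ that does not lead to the terminal, and there is at most one such half-edge. So $s\le1$. If $s=1$, this half-edge leads to $w$. Then $v$ is unmatched or matched with $w$, whence $\nu'\le\nu$. In all cases the factor is at most $N^{-1}$, which completes the induction. ∎

**4.4. Proof of Proposition 4.1.1.** The diagrams with $m=0$ sum to $\sum_ac_a\|h_a\|^2$, where $c_a\ge1$ and $c_d=d!$. For $d\ge5$ all other diagrams are negligible, and we are done.

Let $d\in\{3,4\}$ and $j=4-d$. There are three ways to take the trace $h_j$, so $c_j=9$. On a special side with no absorbed vertex, the cut edge, if there is one, starts at the terminal.

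Join $2d-4$ indices of $h$ to free indices of $B_1$, and join the two remaining indices of $B_1$ to each other. Let $\Theta(h)\in(\mathbb R^N)^{\otimes j}$ be the sum of all these Wick-ordered contractions, multiplied by $-\frac{td}2N^{1-d}$. By Lemma 4.2.1,
$$|\Theta(h)|\le CN^{0.01}\|h\|.\tag{5}$$
Up to negligible diagrams, $G_1$ contributes $2\langle3h_j,\Theta(h)\rangle$ and $G_2$ contributes $:\!|\Theta(h)|^2\!:$. In the latter, the two ways of assigning the copies of $B_1$ to the terminals cancel the factor $1/2!$. The $G_k$ with $k\ge3$ contribute only negligible diagrams.

The difference $|\Theta|^2-:\!|\Theta|^2\!:$ is a sum of splicings of one or two pairs of vertices from opposite sides. Each is a diagram times a factor at most $N^{-1}$:

- One splicing without a circle gives at most $N^{2-d}$.
- One splicing creates at most one circle, and only if both vertices have loops. For $d=4$ the factor is then at most $N^{-1}$. For $d=3$ the two marked edges merge; we mark the resulting edge, and the factor is again $N^{-1}$.
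- Two splicings create at most two circles and give at most $N^{4-2d}$.

Thus the surviving terms form a square:
$$N^d\sum_{k\le K}\int h^2G_k\,dp=\sum_{a\ne j}c_a\|h_a\|^2+|3h_j+\Theta(h)|^2+O(N^{-0.2})|h|_*^2.$$
By (5), $|h|_*^2$ is at most $CN^{0.02}$ times the main term. The main term is at least $d!\,\|h\|^2$, and the proposition follows. ∎

## §5. Chirality of typical hypersurfaces

**5.1. The main statement.**

**5.1.1. Theorem.** *Fix $d\ge3$ and $\theta,A>0$. Let $X$ be a Kostlan random real hypersurface of degree $d$ and even dimension $n$. With probability $1-O(n^{-A})$, it is chiral, and*
$$(d-1)^{(1/2-\theta)n}\le\operatorname{md}(X)\le(d-1)^{(1/2+\theta)n}.$$

We use twice that $H_p$ is independent of $\Pi_pf$ and has the law of $\sqrt{d(d-1)}\,W$. Here $W$ is the symmetric Gaussian matrix of order $N-1$ with variance $1$ off the diagonal and $2$ on it.

**5.2. The upper bound.** Let $f'$ be an independent Kostlan form, and put $f_s=f\cos s+f'\sin s$ for $0\le s\le\pi/2$. Almost surely this path lies in $\mathcal U$, and its singular members correspond to the zeros of $(p,s)\mapsto\Pi_pf_s$. The Jacobian at a zero is $|\partial_sf_s(p)\det(H_p/\sqrt d)|$, where $H_p$ refers to $f_s$. By the Kac–Rice formula [AW], the expected number of singular members is at most
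$$C\operatorname{vol}(S^{N-1})(2\pi)^{-N/2}(d-1)^{(N-1)/2}\,\mathbb E|\det W|.$$

Since $N-1$ is odd, $|\det W|$ has the law of $\sqrt2\,\chi_1\chi_3^2\chi_5^2\cdots\chi_{N-1}^2$ with independent factors [BL]. Its mean is thus $C(N-1)!!$. Also $\operatorname{vol}(S^{N-1})(2\pi)^{-N/2}=1/(N-2)!!$. So the expectation is $O(\sqrt N(d-1)^{N/2})$.

The mirror image of $f$ is again a Kostlan form independent of $f'$. Join it to $f'$ in the same way and apply Markov's inequality. ∎

**5.3. A measure concentrated on near-nodes.** Put $\mu=G(p)\,dp$.

**5.3.1. Lemma.** *If $\alpha$ is small enough, the following hold with overwhelming probability.*

*(a) $\int h^2d\mu\ge N^{-d}$ for every unit $h\in L_f$.*

*(b) $|\int h\operatorname{sgn}f\,d\mu|\le\varepsilon$ for every unit $h\in\mathcal P$.*

*(c) The pairs of points at distance at most $2\varepsilon$ have $\mu\times\mu$-measure at most $\varepsilon^{-21}(d-1)^{-N/2}$.*

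*(d) The total mass of $\mu$ is at most $\varepsilon^{-1/2}$. The points that are not near-nodes have mass at most $\varepsilon^{1/2}$.*

*Proof.* Let $\rho=\langle p,q\rangle$. The inner product of the forms $\langle p,x\rangle^{d-1}\langle v,x\rangle$ and $\langle q,x\rangle^{d-1}\langle w,x\rangle$ is
$$\tfrac1d\big(\rho^{d-1}\langle v,w\rangle+(d-1)\rho^{d-2}\langle p,w\rangle\langle q,v\rangle\big).$$
Let $s_1,\dots,s_N$ be the cosines of the principal angles between $U_p$ and $U_q$. By this formula, $N-2$ of them equal $|\rho|^{d-1}$ and the other two are at most $2d|\rho|$. Computing in principal coordinates, we get
$$\sum_kz^k\,\mathbb E[G_k(p)G_k(q)]=\prod_i(1-zt^2s_i^2)^{-1/2},\tag{6}$$
a series with non-negative coefficients.

The density of $\rho$ is at most $\sqrt N(1-\rho^2)^{(N-3)/2}$. Put $\rho_0=1/(4d)$. By (6), the product of this density with $\mathbb E[G(p)G(q)]$ is at most
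$$\frac{\sqrt N}{\sqrt{1-\rho^2}}\big(1+\rho^2+\dots+\rho^{2d-4}\big)^{-(N-2)/2}\times\begin{cases}4/3,&|\rho|\le\rho_0,\\ \varepsilon^{-20},&|\rho|>\rho_0.\end{cases}\tag{7}$$
For small $\alpha$, the integral of (7) over $|\rho|>\rho_0$ is $O(\varepsilon^{20})$. Its integral over $|\rho|>N^{-0.4}$ is $O(e^{-cN^{0.2}})$.

(a) Let $R=\sum_{k>K}G_k$. For $|\rho|\le N^{-0.4}$, formula (6) with $z=\sqrt N$ gives $\mathbb E[R(p)R(q)]\le2N^{-K/2}$. For other $\rho$ we use (7). Hence
$$\mathbb E\Big\|\int p^{\otimes2d}R(p)\,dp\Big\|^2=O(N^{-K/2}).$$
So $|\int h^2R\,dp|\le N^{-d}$ for all unit $h$, outside an event of probability $O(N^{2d-K/2})$. Apply Proposition 4.1.1 with $K$ arbitrarily large.

(b) For $|\rho|\le\rho_0$, the covariance $\Sigma$ of $(\Pi_pf,\Pi_qf)$ satisfies $\|\Sigma^{-1}-I\|\le1$. Weighting the law by $G(p)G(q)$ replaces $\Sigma^{-1}$ by $\varepsilon^{-20}I+(\Sigma^{-1}-I)$. Under the weighted law, $f(p)$ and $f(q)$ therefore have correlation $O(\varepsilon^{20})$, and so do their signs. Together with (7), this gives
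$$\mathbb E\Big\|\int p^{\otimes d}\operatorname{sgn}f(p)\,d\mu\Big\|^2=O(\sqrt N\varepsilon^{20}).$$
Apply Markov's inequality.

(c) Integrating (7) over $\rho^2\ge1-4\varepsilon^2$ bounds the expected measure by $C\sqrt N\varepsilon^{-20}(d-1)^{-N/2}$. Apply Markov's inequality.

(d) The expected total mass is $1$. The expected mass of the exceptional set is the probability that a fixed $p$ is not a near-node after $\Pi_pf$ is multiplied by $\varepsilon^{10}$.

The first two conditions fail with probability $O(N\varepsilon)$. For the third, write $H_p=H^0+sI$ with $H^0$ traceless. Then $s$ is a Gaussian variable of variance at least $c/N$, independent of $H^0$. So some eigenvalue lies in $[-\varepsilon,\varepsilon]$ with probability $O(N^{3/2}\varepsilon)$. Markov's inequality gives both assertions. ∎

**5.4. The lower bound.** With overwhelming probability, $f$ is non-singular and rigid, and satisfies Lemma 5.3.1. Let $h\in L_f$ be a unit vector, so that $|h|\le1$ on the sphere.

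By (a) and (b), the negative part of $h\operatorname{sgn}f$ has integral at least $(N^{-d}-\varepsilon)/2$. By (d), the set $S$ of near-nodes blocking $h$ then has $\mu(S)\ge N^{-d}/3$.

A maximal $\varepsilon$-separated subset of $S$, with $M$ points, yields a partition of $S$ into $M$ sets of diameter at most $2\varepsilon$. By Cauchy–Schwarz and (c),
$$\mu(S)^2\le M\varepsilon^{-21}(d-1)^{-N/2}.$$
Thus $M\ge\varepsilon^{22}(d-1)^{N/2}$. Proposition 3.2.1, with $L=L_f$ and $\alpha$ small, completes the proof of Theorem 5.1.1. ∎

## §6. The largest mirror distance

**6.1. The main statement.**

**6.1.1. Theorem.** *Fix $d\ge3$. The maximum of $\operatorname{md}(X)$ over real non-singular hypersurfaces of degree $d$ and even dimension $n$ is $(d-1)^{n+o(n)}$.*

A generic line meeting the classes of $X$ and $X'$ shows that $\operatorname{md}(X)\le N(d-1)^{N-1}$. It remains to construct examples.

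**6.2. The construction.** Let $T$ be the Chebyshev polynomial of degree $d$. Let $\varphi$ be a generic polynomial of degree $d$ close to $T(y_1)+T(y_2)$, with the constant term adjusted to make its mean critical value zero. It has $(d-1)^2$ real non-degenerate critical points, and its critical values are distinct and non-zero.

We use Max Noether's theorem in the following form. Suppose that $q$ polynomials of degree $d-1$ in $q$ variables have only simple common zeros, and none at infinity. Then every polynomial of degree $e$ vanishing at these zeros is a combination of them with coefficients of degree at most $e-d+1$.

By genericity, the part of $\varphi$ of degree $d-1$ is not in the span of the two derivatives of its leading part. On its critical set, $\varphi$ equals $\varphi-\frac1d\sum y_i\partial_i\varphi$. By Noether's theorem, it therefore agrees there with no polynomial of degree at most $d-2$. Let $\varphi'\ne0$ be its component orthogonal to such polynomials, for the uniform measure on the critical set.

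Split $x\in\mathbb R^{N-1}$ into blocks $x_0\in\mathbb R$ and $x_1,\dots,x_{n/2}\in\mathbb R^2$. Let $\varphi_0=T+\text{const}$ have mean critical value zero, and let $\varphi_i=\varphi$ for $i\ge1$. Choose independent weights $b_i$ with a fixed Lipschitz density on $\mathbb R$ supported in $[1,2]$. Define a form $f$ by
$$f(1,x)=F(x)+\delta\,\xi(1,x),\qquad F(x)=\sum b_i\varphi_i(x_i),\qquad\delta=e^{-\sqrt N}.$$
It is almost surely non-singular, and by Lemma 2.2.1 it is rigid with overwhelming probability. The estimates below hold conditionally on any $\xi$ with $\|\xi\|\le N^d$.

The critical set $Z=\prod Z_i$ of $F$ has $(d-1)^{N-1}$ points. Each $z\in Z$ gives a critical point $x_z$ of $f(1,x)$, with critical value $v_z$. Up to errors $O(\delta N^C)$,
$$x_z=z,\qquad v_z=F(z),\qquad\partial v_z/\partial b_i=\varphi_i(z_i).\tag{8}$$

The unit vectors $p_z$ in the directions $(1,x_z)$ are $N^{-C}$-separated. If $\varepsilon^{10}\le|v_z|\le2\varepsilon^{10}$, then $p_z$ is a near-node. The first two conditions follow from Euler's identity. For the third, the full Hessian sends $p_z$ to $(d-1)\nabla f(p_z)$. Projecting along $p_z$ therefore compares $H_{p_z}$ with the affine Hessian and gives $\|H_{p_z}^{-1}\|\le N^C$.

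Write $\mathbb E_z$ and $\|\cdot\|_2$ for the mean and the norm on $Z$. In each block, apply Gram–Schmidt to the monomials in order of degree, discarding those that are dependent on $Z_i$. The products $e_J$ of the resulting polynomials, of total degree at most $d$, are orthonormal on $Z$. Their homogenizations have bounded norms. By Noether's theorem, they span a subspace $\mathcal P'\subset\mathcal P$ of codimension at most $N(N-1)$.

For $w=\sum w_i(z_i)$ with all $w_i$ of mean zero, put
$$D(w)h=\sum_i\mathbb E_{z_i}[w_ih].$$
On $Z$, write $F=F'+F''$, where $F'=\sum_{i\ge1}b_i\varphi'(z_i)$. The operator $D(F')$ maps $\mathcal P'$ to polynomials of degree at most $1$. Hence
$$L=\mathcal P'\cap\ker D(F')$$
has codimension at most $N^2$ in $\mathcal P$.

**6.3. Small critical values.** Let $\psi_\pm$ be the uniform probability densities on $\pm[\varepsilon^{10},2\varepsilon^{10}]$, and let $\psi_0$ be the centred Gaussian density of variance $\delta^2$. Define measures on $Z$ by
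$$\mu_\pm(\chi)=\mathbb E_z[\chi(z)\psi_\pm(v_z)],\qquad\mu_0(\chi)=\mathbb E_z[\chi(z)\psi_0(F(z))].$$

**6.3.1. Lemma.** *For small $\alpha$, with probability tending to $1$, we have $|\mu_\pm(\chi)-\mu_0(\chi)|\le\delta^{1/3}$ for all $\chi=e_Je_{J'}$.*

*Proof.* Put $Y_z=\psi_\pm(v_z)-\psi_0(F(z))$. Suppose that the vectors $(\varphi(z_i))_{i\ge1}$ and $(\varphi(z_i'))_{i\ge1}$ are not proportional. Their entries lie in a fixed finite set, so some minor, say in positions $i,j$, has absolute value at least $c$. Fix the weights other than $b_i,b_j$.

Pair either of $v_z,F(z)$ with either of $v_{z'},F(z')$. By (8), each of these four pairs, as a function of $(b_i,b_j)$, is $\delta N^C$-close in $C^1$ to the same invertible affine map. Their densities are thus within $\delta N^C$ of one Lipschitz function. It follows that $|\mathbb E_bY_zY_{z'}|\le\delta N^C$.

For each $z$ there are at most $(d-1)^3$ remaining points $z'$. For these, $|\mathbb E_bY_zY_{z'}|\le C\varepsilon^{-10}$, because $v_z$ and $F(z)$ have bounded densities. Hence
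$$\mathbb E_b|\mu_\pm(\chi)-\mu_0(\chi)|^2\le\delta N^C+C\varepsilon^{-10}/|Z|.$$
There are at most $N^C$ functions $\chi$, so Markov's inequality suffices. ∎

**6.3.2. Lemma.** *With probability tending to $1$, we have $\mu_0(1)\le1$, and $\mu_0(h^2)\ge cN^{-1/2}$ for all $h\in L$ with $\|h\|_2=1$.*

*Proof.* By Fourier inversion,
$$\mu_0(\chi)=\frac1{2\pi}\int e^{-\delta^2s^2/2}\,\mathbb E_z[\chi e^{isF}]\,ds.$$
The function $\chi=e_Je_{J'}$ depends on at most $2d$ blocks. Each other block with index $j\ge1$ contributes an independent factor, and
$$\mathbb E_{b_j}\big|\mathbb E_{z_j}e^{isb_j\varphi}\big|\le e^{-c\min(s^2,1)}.$$
So, with probability tending to $1$, the range $|s|>N^{-0.4}$ contributes $O(e^{-cN^{0.2}})$ for all these $\chi$. This already gives $\mu_0(1)\le1$.

Let $|s|\le N^{-0.4}$. Write $e^{isb_j\varphi_j}=a_j(1+w_j)$ with $w_j$ of mean zero. Then
$$w_j=isb_j\varphi_j+O(s^2),\qquad\prod a_j=e^{-s^2\|F\|_2^2/2}\big(1+O(N|s|^3)\big).$$
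Split the functions on $Z_j$ into constants and functions of mean zero. Block Gaussian elimination factors multiplication by $1+w_j$ as
$$(1+D(w_j))^T(1+Q_j)(1+D(w_j)),$$
where $Q_j$ acts only on the second summand and has norm $O(|s|)$.

Say that a function has *order* at most $d$ if it is a sum of functions of at most $d$ blocks each. On such functions, the operators $D(w)$ commute, lower the order, and have norm at most $C\|w\|_2$. Moreover, $\prod(1+Q_j)=1+O(|s|)$ there. Since $D(w_j)^2=0$, taking the tensor product gives
$$\mathbb E_z[h^2e^{isF}]=e^{-s^2\|F\|_2^2/2}\Big(\mathbb E_z\big[(e^{isD(F)}h)^2\big]+O\big(N^{-1/2}(1+|s|\sqrt N)^{2d+3}\big)\Big).$$

The same formula holds for $F''$. Now $D(F')h=0$ and $\|F\|_2^2=\|F'\|_2^2+\|F''\|_2^2$, with $cN\le\|F'\|_2^2\le CN$. Comparing the two formulas and integrating, we obtain
$$\mu_0(h^2)=\frac1{\sqrt{2\pi}\,\|F'\|_2}\,\mathbb E_z\Big[h^2\exp\Big(-\frac{(F'')^2}{2\|F'\|_2^2}\Big)\Big]+O(1/N).$$
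On functions of bounded order, multiplication by $F''$ is $D(F'')+D(F'')^T+O(1)$. Therefore $\mathbb E_z[h^2(F'')^2]\le CN$. Jensen's inequality for the probability density $h^2$ completes the proof. ∎

**6.4. End of the proof.** Let $h\in L$ with $\|h\|_2=1$. Then $\|h\|$ and $\max_Z|h|$ are at most $N^C$. The two lemmas give
$$\mu_\pm(1)\le2,\qquad\mu_\pm(|h|)\ge N^{-C},\qquad|\mu_+(h)-\mu_-(h)|\le\delta^{1/4}.$$
Hence $\mu_+(h_-)+\mu_-(h_+)\ge N^{-C}$, where $h_\pm$ are the positive and negative parts of $h$.

Each point has mass at most $\varepsilon^{-10}/|Z|$. So at least $N^{-C}\varepsilon^{10}|Z|$ points $z$ satisfy
$$\varepsilon^{10}\le|v_z|\le2\varepsilon^{10},\qquad\operatorname{sgn}(v_z)h(z)\le-N^{-C}.$$
By (8), the corresponding near-nodes $p_z$ block $h/\|h\|$. Proposition 3.2.1 gives $\operatorname{md}(X)\ge\varepsilon^{11}(d-1)^{N-1}$. Since $\alpha$ is arbitrarily small, Theorem 6.1.1 follows. ∎

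## §7. Chirality in large degree

**7.1. Preliminaries and the main statement.** We call $X$ *topologically chiral* if $X(\mathbb R)$ is not smoothly ambient isotopic to its mirror image. This implies that $X$ is chiral.

**7.1.1. Theorem.** *Let $n\ge2$ be even.*

*(a) Topologically chiral hypersurfaces of dimension $n$ exist in every degree $d\ge12$.*

*(b) A Kostlan random hypersurface of dimension $n$ is topologically chiral with probability tending to $1$ as $d\to\infty$.*

Together with Theorem 5.1.1 for $3\le d\le11$, this gives the following.

**7.1.2. Corollary.** *Chiral hypersurfaces exist for all but finitely many pairs $(n,d)$ with $n\ge2$ even and $d\ge3$.*

In the unit sphere of $\mathbb R^{N/2}\times\mathbb R^{N/2}$, take the great spheres $x=0$, $y=0$ and $x=y$. Stereographic projection turns them into round spheres $\gamma_1,\gamma_2,\gamma_3\subset\mathbb R^{n+1}$ with pairwise linking numbers $\pm1$. Let $Y$ consist of the boundaries of thin tubes $T_i$ about the $\gamma_i$, together with the boundaries of $i-1$ small disjoint balls inside $T_i$.

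A diffeomorphism of $\mathbb RP^{n+1}$ preserving $Y$ preserves each $T_i$, since the tubes contain different numbers of spheres. It sends $[\gamma_i]\in H_{n/2}(T_i)$ to $\pm[\gamma_i]$. The product
$$\operatorname{lk}(\gamma_1,\gamma_2)\operatorname{lk}(\gamma_2,\gamma_3)\operatorname{lk}(\gamma_3,\gamma_1)$$
does not depend on these signs, but changes sign with the ambient orientation. Hence the diffeomorphism preserves orientation. The same argument applies inside a large ball $D_0\supset Y$, and to the union of $Y$ with the hyperplane at infinity.

**7.2. Proof of (a).** Choose generic points $z_1,z_2\in\gamma_3$ and $z_3\in\gamma_2$. The set $\gamma_i\cup\{z_i\}$, together with its tangent spaces, is cut out by quadrics. Take the products of a linear form vanishing on $\gamma_i$ with one vanishing at $z_i$, and add a quadric through $z_i$ that cuts out $\gamma_i$ in its span. Let $P_i$ be the sum of the squares of a basis of these quadrics.

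Let $w_i$ be a positive quartic that is at least $1$ on $\gamma_i$ and very small at $z_i$. For small $\tau>0$, the quartic $P_i=\tau w_i$ bounds a tube about $\gamma_i$ and a much smaller ball about $z_i$. The form $\prod(P_i-\tau w_i)$ thus has degree $12$ and real locus isotopic to $Y$.

To raise the degree, multiply by a power of a definite quadric and, if necessary, by the equation of the hyperplane at infinity. A small perturbation removes the imaginary singular points. ∎

**7.3. Proof of (b).** Count the smoothly embedded balls $D\subset\mathbb RP^{n+1}$ for which $(D,D\cap X)$ is diffeomorphic to $(D_0,\partial D_0\cup Y)$, each with the sign of this diffeomorphism. The total $I(f)$ is an isotopy invariant that changes sign under reflection. We prove that
$$\sup_j|\mathbb P(I=j)-\mathbb P(I=j+1)|\to0.\tag{9}$$
This forces $\mathbb P(I=0)\to0$.

The birth of the last small sphere of a positive copy of the model raises $I$ by exactly one. Indeed, the only other balls affected strictly contain $D$. In them a spherical component separates the tubes from the boundary, so they are counted neither before nor after the birth.

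Fix a unit vector $p$. The field $F_d(y)=f(p+y/\sqrt d)$, $y\in p^\perp$, converges in law in $C^2_{\rm loc}$ to the Gaussian field $F$ with covariance $e^{\langle y,y'\rangle}$. Adding $s\langle p,x\rangle^d$ to $f$ adds the constant $s$ to $F_d$.

Let $s$ range over a bounded interval, and apply the Kac–Rice formula to the singular points of this pencil. At angular distance $\vartheta$ from $p$, the value and the gradient have joint density $O(d^{-(n+1)/2})$. The expected Jacobian is $O(d^{n+1}\cos^d\vartheta)$. Hence, for large $d$, the expected number of singular points outside the ball $B_R=\{|y|\le R\}$ is at most
$$e(R)=C\int_{|y|>R/2}e^{-|y|^2/2}dy.$$

The same computation shows that $F$ almost surely has finitely many critical points with values in any bounded interval. Its critical values are almost surely distinct, by Bulinskaya's lemma [AW] applied to $(\nabla F(y),\nabla F(y'),F(y)-F(y'))$.

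For $\tau>0$, let $O_R\subset C^2(B_R)$ be the following open set. A function $\phi$ belongs to it if the family $\{\phi+s=0\}$, $0\le s\le\tau$, has exactly one singular point, occurring at an interior value of $s$, and this point is a non-degenerate birth completing a positive model in the interior of $B_R$. The field $F$ has full support, and $F(0)$ is independent of $F-F(0)$. By the previous paragraph, there are therefore $\tau,c>0$ such that $\mathbb P(F\in O_R)\ge2c$ for all large $R$.

Choose a continuous functional $0\le\Phi\le\mathbf 1_{O_R}$ that vanishes for large $|\phi(0)|$ and has $\mathbb E\Phi(F)\ge c$. Put
$$\Psi(\phi)=\Phi(\phi-\tau)e^{\tau\phi(0)-\tau^2/2}.$$
Then $\Psi$ is bounded and continuous, and $\mathbb E\Psi(F)=\mathbb E\Phi(F)$. Shifting the Gaussian coordinate $f(p)$ by $\tau$ gives
$$\big|\mathbb E[\Phi(F_d)\mathbf 1_{I=j}]-\mathbb E[\Psi(F_d)\mathbf 1_{I=j+1}]\big|\le e(R).$$

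Both $I$ and the law of $f$ are invariant under $SO(N)$. So the covariance of $\Phi(F_d)$ with $\mathbf 1_{I=j}$ is unchanged if $\Phi(F_d)$ is averaged over $K$ rotations taking $p$ to distinct projective points. The $K$ local fields converge to independent copies of $F$. This covariance is therefore at most $K^{-1/2}+o(1)$ in absolute value, and so tends to zero uniformly in $j$. The same holds for $\Psi$.

Thus the upper limit of the expression in (9) is at most $e(R)/c$. Let $R\to\infty$. ∎

## §8. Concluding remarks

**8.1. The remaining pairs.** It is natural to ask whether cubic surfaces are the only exception in Corollary 7.1.2. We have not proved this. Any other exception has $3\le d\le11$ and dimension below the threshold implicit in Theorem 5.1.1. We have not estimated that threshold, and our method says nothing about cubic sixfolds or quintic surfaces.

**8.2. Maximal cubics.** The arguments of §§5–6 give no control over the Betti numbers of the real locus. They do not decide whether the chiral $M$- and $(M-1)$-cubics of [FK1] have counterparts in every large even dimension.
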